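# The cohomology of the Lie algebra of Hamiltonian vector fields beyond degree two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Janssens and Vizman computed the second continuous cohomology of the Lie algebra $\mathrm{ham}(X)$ of Hamiltonian vector fields. We treat all degrees. For a connected symplectic manifold $X$, every $H^k(\mathrm{ham}(X))$ is finite-dimensional if and only if $X$ has finite Betti numbers. The main step is degreewise finite-dimensionality for formal Hamiltonian vector fields in every dimension. We also compute $H^3(\mathrm{ham}(X))$ for all connected $X$, and remove the finiteness hypothesis from the theorem on the universal central extension.

## 1. Introduction

Let $(X,\omega)$ be a connected symplectic manifold of dimension $2n\ge2$. We put $i_{X_f}\omega=-df$ and $\{f,g\}=\omega(X_f,X_g)$. Write $\mathfrak g=C^\infty(X)$ for the Poisson Lie algebra, so that $\mathrm{ham}(X)=\mathfrak g/\mathbb R$. Write $\mathfrak p=\mathbb R[[p_1,q_1,\dots,p_n,q_n]]$ for the formal Poisson algebra. Lie algebra cohomology is continuous, with trivial real coefficients and differential $\mathbf d$. Homology and cohomology of spaces have real coefficients.

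### Previous results

Janssens and Vizman [JV] proved that $H^2(\mathfrak g)\cong H^1_c(X)$. They showed that $H^2(\mathrm{ham}(X))$ is $H^1(X)$ for compact $X$ and $H^1_c(X)\oplus\mathbb R$ otherwise. Let $\delta$ be the Koszul–Brylinski differential, for which $\delta(f\,dg)=\{f,g\}$, and put
$$\widehat{\mathfrak g}=\Omega^1(X)/\delta\Omega^2(X),\qquad [[\alpha],[\beta]]=[\delta\alpha\; d\delta\beta].$$
Their main theorem says that $\widehat{\mathfrak g}\to\mathrm{ham}(X)$, $[\alpha]\mapsto X_{\delta\alpha}$, is universal for central extensions with finite-dimensional kernel. If $b_{2n-1}(X)<\infty$, it is universal for all linearly split central extensions. The divergence-free analogue is in [JRV].

For the algebra of all vector fields on a closed manifold, Gelfand and Fuks [GF] proved finite-dimensionality in every degree. There the Euler field reduces the formal complex to a finite-dimensional one. The Euler field is not Hamiltonian, and the formal Hamiltonian algebra has exotic classes of positive weight [GKF, KM]. The Hamiltonian problem on a manifold is listed as open in [Mi]. The best results I know towards it are these.

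- The formal cohomology is known in non-positive weights [GKF] and in a stable range of degrees [GS].
- Fuchs [Fu] proved degreewise finite-dimensionality for the formal Hamiltonian algebra of the plane.
- Feigin, Kanel-Belov and Khoroshkin [FKK] proved it for subalgebras of finite codimension in the algebra of all polynomial vector fields. Hamiltonian algebras have infinite codimension.
- Particular higher cocycles have been studied, for instance on tori [GM] and the cocycle $\int f\{g,h\}\omega^n$ (see [No]). Local cohomology with adjoint coefficients is known in low degrees [Ve, DGL].

### New results

**Theorem A.** *For every $k\ge1$ the following are equivalent:*

1. *$H^i_c(X)$ is finite-dimensional for all $i<k$;*
2. *$H^i(C^\infty(X))$ is finite-dimensional for all $i\le k$;*
3. *$H^i(\mathrm{ham}(X))$ is finite-dimensional for all $i\le k$.*

*If $X$ has finite Betti numbers, for example if $X$ is compact, then $C^\infty(X)$, $\mathrm{ham}(X)$ and the algebra of symplectic vector fields have finite-dimensional cohomology in every degree.*

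**Theorem B.** *Let $P=\mathbb R[p_1,q_1,\dots,p_n,q_n]$, and let $\mathfrak h\subset P$ be a Lie subalgebra containing a power of the ideal of the origin. For every $k$, the $\mathfrak h$-module $P^{\otimes k}$ is Noetherian and $H_k(\mathfrak h)$ is finite-dimensional. The spaces $H^k(\mathfrak p)$ and $H^k(\mathfrak p/\mathbb R)$ are finite-dimensional for all $k$ and $n$.*

**Theorem C.** *If $X$ is compact, then*
$$H^3(\mathrm{ham}(X))\cong H^2(X)\oplus\mathbb R,\qquad H^3(C^\infty(X))\cong H^2(X)\oplus\mathbb R\oplus H^1(X).$$
*If $X$ is noncompact, then $H^3(C^\infty(X))\cong H^2_c(X)$ and*
$$H^3(\mathrm{ham}(X))\cong\Big\{[\beta]\in H^2_c(X):\int_X\beta\wedge\omega^{n-1}=0\Big\}.$$

**Theorem D.** *Let $\mathfrak e$ be a Hausdorff locally convex Lie algebra, and let $\mathfrak e\to\mathrm{ham}(X)$ be a continuous open surjective homomorphism with central kernel. There is a unique continuous homomorphism $\widehat{\mathfrak g}\to\mathfrak e$ over $\mathrm{ham}(X)$.*

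Theorem D needs neither a bound on Betti numbers nor a linear splitting. Openness is automatic if the extension is linearly split or $\mathfrak e$ is Fréchet.

To my knowledge Theorems A, C and D are new, and Theorem B is new for $n\ge2$. The proofs of A, B and C do not use [JV] or [Fu]. In degrees $k\ge4$ we obtain finiteness and a spectral sequence (Theorem 4.2), but no closed formula.

## 2. Noetherianity: proof of Theorem B

We follow the strategy of [FKK]: split the variables, induct on the number of tensor factors, and use the Artin–Rees lemma. We produce the necessary operators by the density theorem.

Let $A=\mathbb R[p,q]$ with $\{p,q\}=1$, and let $\mathfrak m=(p,q)$. Fix $d\ge3$ and let $\mathfrak n$ be the Lie algebra $\mathfrak m^d$. Let $W_j$ be the space of homogeneous polynomials of degree $j$. The bracket gives an absolutely irreducible action $\rho$ of $W_2\cong\mathfrak{sl}_2$ on $W_j$.

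The space $T_j=A\otimes W_j$ of symmetric covariant tensor fields is a module over the Lie algebra $A$, by Lie derivative:
$$\pi(f)=X_f+H_f,\qquad H_f=\tfrac12f_{pp}\,\rho(p^2)+f_{pq}\,\rho(pq)+\tfrac12f_{qq}\,\rho(q^2).$$
We extend $\pi$ multiplicatively to the tensor algebra of $A$, and use the same letter on quotient modules.

Put $L_1=A/\mathbb R$ and $L_j=T_j$ for $j\ge2$. Define surjective module maps $Q_j:T_j\to L_j$ by $Q_1(g\,dh)=\{g,h\}\bmod\mathbb R$ and $Q_j=\mathrm{id}$ for $j\ge2$. We have $T_0=A$, and the de Rham sequence $0\to A/\mathbb R\to T_1\to A\to0$ is exact. So each $T_j$ has a finite filtration with quotients among $\mathbb R,L_1,L_2,\dots$.

Part (a) of the next lemma is classical (cf. [Ru]). The finite-difference argument is of the kind used in [BF].

**Lemma 2.1.** *(a) The modules $L_j$, $j\ge1$, are simple and pairwise non-isomorphic, and have only scalar endomorphisms.*

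*(b) For $w\in W_j$, $j\ge1$, there are finitely many $a_s\in A$ and $v_s\in L_j$ such that $Q_j(f\otimes w)=\sum_s\pi(fa_s)v_s$ for all $f\in A$.*

*Proof.* (a) The operators $\pi(p)=\partial_q$ and $\pi(q)=-\partial_p$ commute and are locally nilpotent. Their joint kernel in $L_j$ is $W_j$. So every nonzero submodule contains $W_j$, and all assertions follow once we know that $W_j$ generates $L_j$. For $j=1$ this holds because $\{f,q\}=f_p$.

For $j\ge2$ we use the identity
$$\sum_{s=0}^4(-1)^s\binom4s\pi(fq^s)\,\pi(q^{4-s})=6f\rho(q^2)^2 .$$
To check it, note that the left side is $\pi$ applied to $f(y)(q(z)-q(y))^4\in A\otimes A$. This polynomial vanishes to order four on $y=z$. The only terms of $\pi(g)\pi(g')$ with four derivatives on $g,g'$ are $X_g(H_{g'})$ and $H_gH_{g'}$. Only terms with four $q$-derivatives survive. The first has none, and the second gives $\frac14\cdot24f\rho(q^2)^2$.

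Since $\rho(q^2)^2(p^2q^{j-2})=8q^j$, the submodule generated by $W_j$ contains $A\otimes q^j$. It is $\mathfrak{sl}_2$-stable, so it is all of $T_j$.

(b) For $j=1$ we have $Q_1(f\,da)=\pi(f)a$. For $j\ge2$, $a\in W_1$ and $w\in W_j$, the Leibniz rule gives
$$\pi(fa^2)(1\otimes w)-2\pi(fa)(a\otimes w)+\pi(f)(a^2\otimes w)=f\otimes\rho(a^2)w.$$
The vectors $\rho(a^2)w$ span $W_j$. ∎

Let $L=L_{j_1}\otimes\dots\otimes L_{j_k}$, with the diagonal action. View $A^{\otimes k}$ as the polynomials in $k$ points $x_1,\dots,x_k$ of the plane. Let $\mathfrak m_i$ and $I_{il}$ be the ideals of $\{x_i=0\}$ and $\{x_i=x_l\}$, and put
$$J=\prod_i\mathfrak m_i\prod_{i<l}I_{il}.$$
All these ideals are $\mathfrak n$-stable.

**Lemma 2.2.** *Let $u_1,\dots,u_k$ lie in the tensor algebra of $A$. Define a linear map $\Sigma:A^{\otimes k}\to\mathrm{End}(L)$ by*
$$\Sigma(f_1\otimes\dots\otimes f_k)=\sum_{\sigma\in S_k}\ \bigotimes_{l=1}^k\pi(f_{\sigma(l)})\,\pi(u_{\sigma(l)}).$$
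*For large $m$, the space $\Sigma(J^m)$ lies in the image of $U(\mathfrak n)$.*

*Proof.* By multilinearity assume $u_i\in A^{\otimes(r_i-1)}$ with $r_i\ge1$. Order $R=\{(i,s):1\le i\le k,\ 1\le s\le r_i\}$ lexicographically, and call the indices with fixed $i$ a block. View $A^{\otimes R}$ as the polynomials in points $y_a$, $a\in R$. Embed $A^{\otimes k}$ in it by $x_i=y_{(i,1)}$.

By the Leibniz rule, $F\in A^{\otimes R}$ acts on $L$ as $\sum_\phi\pi_\phi(F)$. Here $\phi$ runs over all maps $R\to\{1,\dots,k\}$, and in $\pi_\phi$ the factors indexed by $\phi^{-1}(l)$ act, in order, on the $l$-th factor of $L$.

The operator $\pi_\phi(F)$ depends only on the derivatives of $F$ of order at most $2|R|$ along the subspace
$$\{y_a=y_b\text{ whenever }\phi(a)=\phi(b)\}.$$
Let $\mathfrak d_\phi$ be the ideal of this subspace, and fix $\ell>\max(2|R|,d)$. Then $\pi_\phi$ vanishes on $\mathfrak d_\phi^\ell$.

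Let $\mathfrak d$ be the ideal $\mathfrak d_\phi$ for $\phi(i,s)=i$. Put $K=\prod_a\mathfrak m_a\prod I_{ab}$, where the second product is over pairs in different blocks. In $A^{\otimes R}/\mathfrak d=A^{\otimes k}$, the image of each factor of $K$ contains $J$. Hence $J^c\subset K+\mathfrak d$ for some $c$, and
$$J^{2c\ell}\subset K^\ell+\mathfrak d^\ell .$$
Given $h\in J^{2c\ell}$, choose $h'\in K^\ell$ with $h-h'\in\mathfrak d^\ell$. Put $F=h'\cdot(1\otimes u_1\otimes\dots\otimes1\otimes u_k)$. Then $F\in\mathfrak n^{\otimes R}$, so it acts through $U(\mathfrak n)$.

If $\phi(a)=\phi(b)$ for $a,b$ in different blocks, then $F\in I_{ab}^\ell\subset\mathfrak d_\phi^\ell$ and $\pi_\phi(F)=0$. Otherwise the $k$ blocks have disjoint nonempty images in $\{1,\dots,k\}$. Then $\phi$ is constant on blocks and is given by a permutation. For such $\phi$ we have $\mathfrak d_\phi=\mathfrak d$, so $h'$ may be replaced by $h$. Thus $F$ acts as $\Sigma(h)$. ∎

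**Proposition 2.3.** *Every $T=T_{j_1}\otimes\dots\otimes T_{j_k}$ is a Noetherian $\mathfrak n$-module.*

*Proof.* We induct on $k$; the case $k=0$ is trivial.

*Step 1: $T/J^mT$ is Noetherian for all $m$.* It has a finite filtration with quotients $M/IM$. Here $M\subset T$ is stable under $\mathfrak n$ and under multiplication by $A^{\otimes k}$, and $I$ is some $\mathfrak m_i$ or $I_{il}$. By Artin–Rees, $M\cap I^bT\subset IM$ for large $b$. So $M/IM$ is a subquotient of $T/I^bT$, and it suffices to treat $I^aT/I^{a+1}T$.

For $I=\mathfrak m_i$, this replaces the $i$-th factor by a finite-dimensional module, which is trivial because $d\ge3$. For $I=I_{il}$, it replaces two factors by the single tensor field module $A\otimes W_a\otimes W_{j_i}\otimes W_{j_l}$, which is a finite sum of modules $T_j$. In both cases the induction hypothesis applies.

*Step 2: reduction.* Filter each factor of $T$ by $\mathbb R$ and the $L_j$. Products with a factor $\mathbb R$ are Noetherian by induction. So we may assume all $j_i\ge1$, and it suffices to prove that $L=\bigotimes L_{j_i}$ is Noetherian. Put $Q=\bigotimes Q_{j_i}:T\to L$.

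The group $\Gamma=\{\sigma\in S_k:j_{\sigma(i)}=j_i\text{ for all }i\}$ acts on $L$ by module automorphisms. Thus $L$ is a finite sum of modules $eL$, with $e\in\mathbb R[\Gamma]$ a primitive idempotent. We show that $eL/N$ is Noetherian for every nonzero $\mathfrak n$-submodule $N\subset eL$. This gives the ascending chain condition for $eL$.

*Step 3.* Choose $0\ne t\in N$ and a functional $\lambda=\lambda_1\otimes\dots\otimes\lambda_k$ on $L$ with $\lambda(t)\ne0$. Put
$$\alpha=\sum_{\sigma\in\Gamma}\lambda(\sigma^{-1}t)\,\sigma\ \ne0 .$$
This expression is $\Gamma$-equivariant in $t$, so $\alpha\in e\mathbb R[\Gamma]$. That right ideal is minimal. Hence $\alpha\mathbb R[\Gamma]=e\mathbb R[\Gamma]$ and $\alpha L=eL$.

Choose finite-dimensional $E_j\subset L_j$ with $t\in\bigotimes E_{j_i}$. Let $v=v_1\otimes\dots\otimes v_k\in L$. By Lemma 2.1(a) and the Jacobson density theorem, there is $u_i$ in the tensor algebra of $A$ that acts as $\lambda_i(\cdot)v_i$ on $E_{j_i}$, and as zero on $E_{j_l}$ whenever $j_l\ne j_i$. For these $u_i$, only permutations in $\Gamma$ contribute to $\Sigma(\cdot)t$, and
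$$\Sigma(f_1\otimes\dots\otimes f_k)\,t=\alpha\big(\pi(f_1)v_1\otimes\dots\otimes\pi(f_k)v_k\big).$$
Write this as $\Sigma(h)t=\alpha(h\star v)$ for $h\in A^{\otimes k}$. By Lemma 2.2, $\alpha(J^m\star v)\subset N$ for $m$ large, depending on $v$.

Let $w$ run over a basis of $\bigotimes W_{j_i}$. By Lemma 2.1(b),
$$Q(h\otimes w)=\sum_s(ha_s)\star v_s\qquad\text{for all }h\in A^{\otimes k},$$
with finitely many $a_s\in A^{\otimes k}$ and pure tensors $v_s$. So $\alpha Q(J^mT)\subset N$ for one large $m$. Since $\alpha Q(T)=eL$, the module $eL/N$ is a quotient of $T/J^mT$. Step 1 finishes the proof. ∎

*Proof of Theorem B.* The map $f\mapsto\sum_{s=1}^nf(p_s,q_s)$ is a Lie algebra homomorphism $A\to P$. For large $d$ it sends $\mathfrak n$ into $\mathfrak h$. Through this map $P^{\otimes k}$ is the $\mathfrak n$-module $T_0^{\otimes nk}$. It is therefore Noetherian over $\mathfrak n$, and so over $\mathfrak h$.

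The cycles in $\Lambda^k\mathfrak h\subset P^{\otimes k}$ thus form a finitely generated $\mathfrak h$-module. A Lie algebra acts trivially on its own homology, so $H_k(\mathfrak h)$ is finite-dimensional. The same argument applies to $P/\mathbb R$, since $\Lambda^k(P/\mathbb R)$ is a quotient of $P^{\otimes k}$. Finally, the continuous cochain complexes of $\mathfrak p$ and $\mathfrak p/\mathbb R$ are the graded duals of the chain complexes of $P$ and $P/\mathbb R$. ∎

## 3. The formal cohomology through degree $2n+3$

Let $V=\mathbb R^{2n}$. Let $\bar C$ be the complex of cochains of $\mathfrak p$ of positive degree, let $\bar H$ be its cohomology, and put $h^r=\bar H^{2n+r}$.

The symbol $c(e^{\xi_1},\dots,e^{\xi_k})$ identifies $\bar C^k$ with the alternating polynomials in $\xi_1,\dots,\xi_k\in V^*$. The differential is computed from $\{e^\xi,e^\eta\}=\{\xi,\eta\}e^{\xi+\eta}$.

Translations give an action of $S=\mathbb R[\partial_1,\dots,\partial_{2n}]$ on $\bar C$. The element $\partial_\mu$ multiplies the symbol by the $\mu$-th coordinate of $\sum\xi_i$. Splitting off this sum shows that each $\bar C^k$ is a free $S$-module. Translations are inner derivations, so each $\partial_\mu$ acts by zero on $\bar H$.

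For an $S$-module $M$, consider the double complex $\Lambda^pV^*\otimes M\otimes\bar C^q$ with differentials $\mathbf d$ and $\sum dx^\mu(\partial_\mu\otimes1+1\otimes\partial_\mu)$. The diagonal $S$-module $M\otimes\bar C^q$ is free, so the rows are exact except at $p=2n$. Call the cokernel complex $\mathrm{Loc}(M)$. Taking $\mathbf d$-cohomology first gives a spectral sequence, natural in $M$:
$$E_2^{p,r}=H^p(\Lambda^\bullet V^*\otimes M)\otimes h^r\ \Longrightarrow\ H^{p+r}(\mathrm{Loc}(M)).\tag{1}$$
This Koszul argument is due to Guillemin and Shnider [GS].

For the trivial module, $\mathrm{Loc}(\mathbb R)^k$ consists of the alternating polynomials on $\{\sum\xi_i=0\}$. For $k=3$ put $t=\{\xi_1,\xi_2\}=\{\xi_2,\xi_3\}=\{\xi_3,\xi_1\}$. The cochain $t^3$ corresponds to Vey's cocycle [Ve].

**Lemma 3.1.** *We have $h^r=0$ for $r\le0$ and for $r=2$, and $h^1\cong h^3\cong\mathbb R$. The edge maps $H^r(\mathrm{Loc}(\mathbb R))\to h^r$ send the cocycles $1$ and $t^3$ to generators of $h^1$ and $h^3$.*

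*Proof.* Take $M=\mathbb R$ and pass to $\mathfrak{sp}(V)$-invariants. This is exact, since all terms are sums of finite-dimensional modules. As $\mathfrak{sp}(V)\subset\mathfrak p$ acts trivially on $\bar H$, we obtain
$$E_2=\bigoplus_{i=0}^n\omega^i\otimes h^\bullet\ \Longrightarrow\ H(G),\qquad G=\mathrm{Loc}(\mathbb R)^{\mathfrak{sp}(V)}.$$
Symplectic invariants are polynomials in the pairings. So $G^1=\mathbb R$, $G^2=0$, and $G^3$ consists of the odd polynomials $\varphi(t)$.

On $\xi_1+\dots+\xi_4=0$, the functions $a=\{\xi_1,\xi_2\}$, $b=\{\xi_2,\xi_3\}$ and $c=\{\xi_3,\xi_1\}$ are algebraically independent, and
$$\mathbf d\varphi=-\sum_{\rm cyclic}\big(a\,\varphi(b-c)+(b-c)\,\varphi(a)\big).$$
Expanding shows that this vanishes for $t$ and $t^3$. For $\varphi=t^m$ with $m\ge5$ odd, the coefficient of $a^{m-2}b^2c$ is $-\binom m2\ne0$. By homogeneity, $H^3(G)$ has basis $t,t^3$.

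For the least $r$ with $h^r\ne0$, the term $E_2^{0,r}$ survives. Hence $h^r=0$ for $r\le0$, and $h^1=H^1(G)=\mathbb R$. Since $H^2(G)=0$, the map $d_2:h^2\to\omega\otimes h^1$ is injective.

Give $dx^\mu$ weight $-1$, and give a $k$-cochain with symbol of degree $e$ weight $e-2k$. Both differentials preserve weight. So $h^1$ has weight $-2n-2$, and $\omega\otimes h^1$ has weight $-2n-4$. But the cochains of $\mathfrak p$ form an exterior algebra with one generator of weight $-2$, with $2n$ of weight $-1$, and with all others of weight at least $0$. No nonzero cochain has weight $-2n-4$. Therefore $h^2=0$.

We are left with an exact sequence $0\to\omega\otimes h^1\to H^3(G)\to h^3\to0$. In the double complex $t$ has weight $-2n-4$ and $t^3$ has weight $-2n$. So $t^3$ maps to a generator of $h^3\cong\mathbb R$. ∎

## 4. From the formal algebra to the manifold

We adapt the diagonal filtration of Gelfand and Fuks [GF]. By the kernel theorem, $C^k(\mathfrak g)$ is the space of alternating compactly supported distributions on $X^k$. We omit degree zero.

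Let $F_m$ consist of the cochains supported on tuples with at most $m$ distinct entries. It is a subcomplex, because the bracket is a bidifferential operator. We have $F_0=0$, and $F_m^k=C^k(\mathfrak g)$ for $m\ge k$. Put $\mathrm{gr}_m=F_m/F_{m-1}$.

A *partial diagonal* in $X^m$ is a submanifold defined by a possibly empty set of equations $x_i=x_l$. Let $\Delta_m$ be the union of the proper ones. We use two standard facts.

**(S)** (Schwartz [Sc, Ch. III].) In coordinates $(z,w)$, a distribution supported on $\{w=0\}$ is uniquely a locally finite sum $\sum u_\alpha(z)\otimes\partial^\alpha\delta_0(w)$. Its support is the union of the supports of the $u_\alpha$.

**(Ł)** (Łojasiewicz; see [Ma, Ch. VII].) Suppose closed sets $Y,Z$ locally satisfy an inequality $\mathrm{dist}(x,Y)+\mathrm{dist}(x,Z)\ge c\,\mathrm{dist}(x,Y\cap Z)^N$ with $c>0$. Then a compactly supported distribution with support in $Y\cup Z$ is a sum of compactly supported distributions with supports in $Y$ and in $Z$.

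Unions of partial diagonals are locally finite unions of linear subspaces, so (Ł) applies to them. For such a union $Y\subset X^m$, let $\mathcal E_j(Y)$ be the space of compactly supported $j$-dimensional currents on $X^m$ with support in $Y$.

**Lemma 4.1** (cf. [Po])**.** *The complex $\mathcal E_\bullet(Y)$ computes $H_\bullet(Y)$, compatibly with inclusions and permutations of coordinates.*

*Proof.* Let $C_\bullet(Y)$ be spanned by the smooth simplices that lie in some partial diagonal contained in $Y$. It maps to $\mathcal E_\bullet(Y)$ and to the singular complex of $Y$. We show that both maps are quasi-isomorphisms.

Let $Y$ be a single partial diagonal. The linear retraction of a tubular neighbourhood gives a homotopy operator on currents that preserves support in $Y$. So $\mathcal E_\bullet(Y)$ is homotopy equivalent to the complex of compactly supported currents on the manifold $Y$, and de Rham's theorem applies.

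In general write $Y=Y'\cup Z$ and induct on the number of partial diagonals. All three complexes have Mayer–Vietoris sequences. For $C_\bullet$ this is immediate, and for $\mathcal E_\bullet$ it is (Ł). For singular chains it holds because the partial diagonals are subcomplexes of a product triangulation. The five lemma concludes. ∎

**Theorem 4.2.** *For each $m\ge1$ there is a convergent spectral sequence*
$$E_2^{-j,q}=\Big(H_j(X^m,\Delta_m)\otimes(\bar H^{\otimes m})^q\Big)_{S_m}\ \Longrightarrow\ H^{q-j}(\mathrm{gr}_m).$$
*Here $0\le j\le2nm$, the group $S_m$ acts on $\bar H^{\otimes m}$ with Koszul signs, and $d_r$ maps $E_r^{-j,q}$ to $E_r^{-j+r,\,q-r+1}$.*

*Proof. Step 1: the complex $\mathrm{gr}_m$.* Let $\mathbf k=(k_1,\dots,k_m)$ be positive integers with sum $k$. Let $\iota_{\mathbf k}:X^m\to X^k$ repeat the $i$-th entry $k_i$ times. Let $D_{\mathbf k}(Y)$ be the space of compactly supported distributions on $X^k$ that are supported in $\iota_{\mathbf k}(Y)$ and alternating in each block.

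Before imposing alternation, consider distributions supported on tuples with at most $m$ distinct entries, modulo those supported on tuples with fewer. By (Ł), this quotient is the sum of the contributions of the partial diagonals with $m$ blocks. The sum is direct, because two such diagonals meet only in tuples with fewer than $m$ distinct entries.

These diagonals are indexed by surjections $\{1,\dots,k\}\to\{1,\dots,m\}$ modulo $S_m$. The $S_k$-orbits of surjections are indexed by $\mathbf k$, with stabilizers $\prod S_{k_i}$. So alternation gives an isomorphism
$$\Big(\bigoplus_{\mathbf k}D_{\mathbf k}(X^m)/D_{\mathbf k}(\Delta_m)\Big)_{S_m}\cong\mathrm{gr}_m,\tag{2}$$
where $S_m$ permutes blocks with Koszul signs.

*Step 2: a resolution.* Let $\mathcal C\to X$ be the bundle whose fibre at $x$ consists of the positive-degree cochains on the Poisson algebra of $\infty$-jets at $x$. In each degree it is a union of finite-rank bundles. It has the flat connection
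$$(\nabla_vc)(f_1,\dots,f_q)=v\big(c(f_1,\dots,f_q)\big),\qquad f_i\in\mathfrak g,$$
which commutes with the fibrewise differential $\mathbf d$. In a Darboux chart, $\mathcal C$ is trivial with fibre $\bar C$, and $\nabla=d+\sum dx^\mu\partial_\mu$.

Let $B^{-j,q}(Y)$ be the space of currents in $\mathcal E_j(Y)$ with coefficients in $(\mathcal C^{\boxtimes m})^q$. View $j$-currents as forms of degree $2nm-j$ with distribution coefficients. Then $d_\nabla$ and $\mathbf d$ make $B(Y)$ a double complex. Evaluation on jets defines an augmentation $B^{0,\bullet}(Y)\to\bigoplus_{\mathbf k}D_{\mathbf k}(Y)$, which kills the image of $d_\nabla$ by Stokes' theorem.

The augmented rows are exact. To see this, fix $\mathbf k$ and omit alternation, which is an exact operation. Put $Z=\iota_{\mathbf k}(X^m)$ and $E=TX^k|_Z$. Define the $s$-th filtration step by jet order at most $s-j$ on $j$-currents, and by transversal order at most $s$ on distributions supported in $Z$. The filtration is exhaustive, since supports are compact. By (S), its graded pieces are obtained by tensoring $\mathcal E_0(Y)$ with the Koszul complexes
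$$\cdots\to\Lambda^2TZ\otimes S^{s-2}E\to TZ\otimes S^{s-1}E\to S^sE\to S^s(E/TZ)\to0 .$$
These are exact complexes of vector bundles. They split, so they remain exact after tensoring.

Followed by alternation, the augmentation sends $u\otimes c_1\otimes\dots\otimes c_m$ to $\langle u,c_1\wedge\dots\wedge c_m\rangle$. This commutes with $\mathbf d$, because taking the jet at a point is a Lie algebra homomorphism. By (2), the total complex of $(B(X^m)/B(\Delta_m))_{S_m}$ is quasi-isomorphic to $\mathrm{gr}_m$.

*Step 3: the $E_2$ page.* Two Darboux trivializations of $\mathcal C$ differ at each point by a formal symplectomorphism fixing the origin. Such a map is the product of an element of the connected group $\mathrm{Sp}(V)$ and the exponential of a Hamiltonian vanishing to order at least three. Hamiltonians vanishing to order at least two act locally finitely on $\bar C$ and trivially on $\bar H$. So these maps act trivially on $\bar H$.

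The cohomology bundle of $\mathcal C$ is therefore canonically $X\times\bar H$. Its connection is trivial, since each $\partial_\mu$ acts by zero on $\bar H$. The differential $\mathbf d$ is linear over smooth functions and constant in charts. A partition of unity then shows that the $\mathbf d$-cohomology of $B(X^m)/B(\Delta_m)$ is
$$\big(\mathcal E_\bullet(X^m)/\mathcal E_\bullet(\Delta_m)\big)\otimes\bar H^{\otimes m},$$
and that the next differential is the boundary of currents. Apply Lemma 4.1 and take $S_m$-coinvariants. The sequence converges because $j$ is bounded. ∎

## 5. Proof of Theorem A

**(1) implies (2).** By Poincaré duality, (1) says that $H_j(X)$ is finite-dimensional for $j>2n-k$.

We claim that if $Y$ is a union of partial diagonals of dimension at most $2ns$, then $H_j(Y)$ is finite-dimensional for $j>2ns-k$. For one diagonal this is the Künneth formula. Otherwise write $Y=Y'\cup Z$ with $Z$ a diagonal not contained in $Y'$. Then $Y'\cap Z$ is a union of fewer diagonals, of dimension at most $2n(s-1)$. Mayer–Vietoris and induction prove the claim.

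It follows that $H_j(X^m,\Delta_m)$ is finite-dimensional for $j>2nm-k$. The space $(\bar H^{\otimes m})^q$ is finite-dimensional by Theorem B, and vanishes for $q<(2n+1)m$ by Lemma 3.1. Therefore:

$(*)$ *The $E_2$ page for $\mathrm{gr}_m$ is finite-dimensional in each total degree less than $m+k$.*

Only the pieces with $m\le i$ contribute to $H^i(\mathfrak g)$. This proves (2).

**(2) implies (1).** We induct on $k$. For $k=1$, condition (1) always holds. Assume (1) for $k$, and assume that $H^{k+1}(\mathfrak g)$ is finite-dimensional. We must show that $H^k_c(X)$ is finite-dimensional.

For $m=1$, the term $H_{2n-k}(X)\otimes h^1\cong H^k_c(X)$ lies in the bottom row, in total degree $k+1$. It emits no differentials. By $(*)$, it receives only differentials of finite rank. So the edge map $H^k_c(X)\to H^{k+1}(F_1)$ has finite-dimensional kernel.

Also by $(*)$, the space $H^k(C(\mathfrak g)/F_1)$ is finite-dimensional. So $H^{k+1}(F_1)\to H^{k+1}(\mathfrak g)$ has finite-dimensional kernel. Hence $H^k_c(X)$ is finite-dimensional.

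**(2) is equivalent to (3).** Contraction $\iota_1$ with the central element $1\in\mathfrak g$ gives an exact sequence
$$0\to C^i(\mathrm{ham}(X))\to C^i(\mathfrak g)\xrightarrow{\ \iota_1\ }C^{i-1}(\mathrm{ham}(X))\to0 .$$
Surjectivity follows by wedging with evaluation at a point. The associated long exact sequence is
$$\cdots\to H^{i-2}(\mathrm{ham}(X))\to H^i(\mathrm{ham}(X))\to H^i(\mathfrak g)\xrightarrow{\ \iota_1\ }H^{i-1}(\mathrm{ham}(X))\to\cdots\tag{3}$$
The equivalence follows by induction on $i$.

Finally, $\mathrm{ham}(X)$ is a closed ideal in the algebra of symplectic vector fields, with quotient $H^1(X)$. If $X$ has finite Betti numbers, the Hochschild–Serre spectral sequence has $E_1=\Lambda^\bullet H^1(X)^*\otimes H^\bullet(\mathrm{ham}(X))$. This is finite-dimensional in each degree. ∎

## 6. Proof of Theorem C

### 6.1 Reduction to the diagonal

By Lemma 3.1, the lowest nonzero part of $\bar H$ is one-dimensional and has odd degree $2n+1$, and the next degree vanishes. So Theorem 4.2 gives
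$$H^{m+i}(\mathrm{gr}_m)\cong H_{2nm-i}(X^m,\Delta_m)^{\rm sgn}\qquad(i=0,1),$$
where sgn denotes the sign-isotypic part for $S_m$. In particular, $H^1(F_1)=H_{2n}(X)$ and $H^2(F_1)=H_{2n-1}(X)$.

Since $\Delta_m$ has codimension at least two, $H_{2nm}(X^m,\Delta_m)=H_{2n}(X)^{\otimes m}$, and $S_m$ acts trivially on it. Hence $H^m(\mathrm{gr}_m)=0$ for $m\ge2$. It follows that $H^i(\mathfrak g)=H^i(F_1)$ for $i=1,2$, in agreement with [JV], and that
$$0\to H^3(F_1)\to H^3(\mathfrak g)\to H^3(\mathrm{gr}_2)$$
is exact. The transposition fixes $\Delta_2$ pointwise, so
$$H^3(\mathrm{gr}_2)\cong H_{4n-1}(X^2)^{\rm sgn}\cong H_{2n}(X)\otimes H_{2n-1}(X).$$

The external product of currents maps the tensor square of the double complex for $m=1$ to the double complex for $m=2$. It covers the wedge product of cochains and induces the Künneth map on $E_2$. So the wedge product maps $H^1(F_1)\otimes H^2(F_1)$ isomorphically onto $H^3(\mathrm{gr}_2)$. Therefore
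$$H^3(\mathfrak g)=H^3(F_1)\oplus\big(H^1(\mathfrak g)\otimes H^2(\mathfrak g)\big),\tag{4}$$
with the second summand embedded by the wedge product.

### 6.2 The diagonal part

For $U\subset X$ open and $k\ge1$, let $\mathcal K^k(U)$ be the space of alternating distributions on $U^k$ supported on $\{x_1=\dots=x_k\}$. Put $\mathcal K^0=0$. This is a complex of sheaves with $\Gamma_c(\mathcal K)=F_1$. The sheaves are fine: a member $\chi$ of a partition of unity acts by multiplication with $\frac1k\sum_i\chi(x_i)$. So there is a spectral sequence
$$E_2^{p,r}=H^p_c(X,\mathcal H^r(\mathcal K))\ \Longrightarrow\ H^{p+r}(F_1).\tag{5}$$

By (S), in a Darboux chart the stalk of $\mathcal K$ is $\mathrm{Loc}(M)$, where $M$ is the module of germs of distributions. The Poincaré lemma and (1) show that $\mathcal H^r(\mathcal K)$ has stalk $h^r$. The inclusion $\mathbb R\subset M$ induces the edge map of Lemma 3.1. Thus:

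- $\mathcal H^1(\mathcal K)$ is the constant sheaf spanned by $f\mapsto\int f\omega^n$;
- $\mathcal H^2(\mathcal K)=0$;
- each stalk of $\mathcal H^3(\mathcal K)$ is one-dimensional, spanned by the constant-coefficient cocycle with symbol $t^3$.

We show that the last class globalizes. Let $\mathcal A^k(U)$ be the space of $\mathrm{Sp}(V)$-invariant $k$-forms on the symplectic frame bundle of $U$. In a trivialization, $\mathcal A(U)=\Omega(U)\otimes\Lambda\,\mathfrak{sp}(V)^*$. So the cohomology sheaves of $\mathcal A$ vanish in degrees 1 and 2. In degree 3 we get the constant sheaf $\mathbb R$, spanned by the bi-invariant Cartan form of the fibre.

Let $\hat X_f$ be the natural lift of $X_f$ to the frame bundle. Define $\nu:\mathcal A\to\mathcal K$ to be zero in degree zero, and otherwise by
$$\nu(\gamma)(f_1,\dots,f_k)=\int\gamma(\hat X_{f_1},\dots,\hat X_{f_k})\,\omega^n .$$
This is a chain map, by Cartan's formula for $d\gamma$ and the identity $\int X_f(g)\,\omega^n=0$ for compactly supported $f$. In a Darboux chart it sends the Cartan form to a nonzero multiple of
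$$\int\mathrm{tr}\big(DX_{f_1}[DX_{f_2},DX_{f_3}]\big)\,\omega^n ,$$
where $DX_f$ is the Jacobian matrix. Since $DX_{e^\xi}=e^\xi X_\xi\otimes\xi$, the symbol of this cochain is $-2t^3$. Hence $\nu$ is an isomorphism on $\mathcal H^3$.

Now compare (5) with the same spectral sequence for $\mathcal A$. There rows 1 and 2 vanish, so $d_2$ and $d_3$ are zero on $E^{0,3}$. By naturality they are zero on $E^{0,3}$ in (5). The later differentials on $E^{0,3}$ in (5) vanish because $\mathcal H^0(\mathcal K)=0$. We obtain an exact sequence
$$0\to H^2_c(X)\to H^3(F_1)\to H^0_c(X)\to0 .\tag{6}$$
Together, (4) and (6) give both formulas for $H^3(C^\infty(X))$.

If $X$ is compact, then $\mathfrak g\cong\mathrm{ham}(X)\oplus\mathbb R$ as Lie algebras, by the zero-mean normalization. Hence
$$H^i(\mathfrak g)\cong H^i(\mathrm{ham}(X))\oplus H^{i-1}(\mathrm{ham}(X)).$$
For $i=1,2,3$ the left side has dimension $1$, $b_1$ and $b_2+1+b_1$. So $H^i(\mathrm{ham}(X))$ has dimension $0$, $b_1$ and $b_2+1$. This proves the compact case.

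### 6.3 Explicit cocycles and the noncompact case

Let $\mathcal W$ be the algebra of continuous cochains of $\mathfrak g$ with values in the trivial module $\Omega^\bullet(X)$, with total differential $D$. Its elements are alternating forms on $TX\oplus\mathfrak g$. Let $c(v,f)=f$ be the tautological element of degree one, and put $\varpi=\omega-Dc$. Then
$$Dc\big((v,f),(w,g)\big)=v(g)-w(f)-\{f,g\},\qquad\varpi\big((v,f),(w,g)\big)=\omega(v-X_f,\,w-X_g).$$
So $\varpi^{n+1}=0$ and $\iota_1\varpi=0$. The element
$$\tau=c\sum_{i=0}^n\omega^{n-i}\varpi^i$$
satisfies $D\tau=\omega^{n+1}-\varpi^{n+1}=0$.

By Stokes' theorem, $\kappa(\beta)=\int\beta\wedge\tau$ defines a map of complexes of sheaves $\Omega^{\bullet-1}\to\mathcal K^\bullet$, up to signs depending only on the degree. Since $\kappa(1)(f)=(n+1)\int f\omega^n$, it is an isomorphism on $\mathcal H^1$. Thus the first map of (6) is, up to a nonzero scalar, $[\beta]\mapsto[\kappa(\beta)]$.

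Let $X$ be noncompact. Then $H^1(\mathfrak g)=0$, and $\kappa$ induces an isomorphism $H^2_c(X)\to H^3(\mathfrak g)$. By (3), $H^1(\mathrm{ham}(X))=0$ and
$$H^3(\mathrm{ham}(X))=\ker\big(\iota_1:H^3(\mathfrak g)\to H^2(\mathrm{ham}(X))\big).$$

Fix $x\in X$, and put $c_x(f)=f(x)$ and $\psi=-\mathbf dc_x$. Then $\psi$ is the Kostant–Souriau cocycle on $\mathrm{ham}(X)$. Its class is nonzero, by (3) and $H^1(\mathfrak g)=0$. We have
$$\varpi=\omega+\psi-D(c-c_x),\qquad\iota_1(c-c_x)=0 .$$
So $\varpi$ is cohomologous to $\omega+\psi$ in the subalgebra $\ker\iota_1\subset\mathcal W$, which consists of the $\Omega^\bullet(X)$-valued cochains of $\mathrm{ham}(X)$. Also $\iota_1\tau=\sum_i\omega^{n-i}\varpi^i$. For a closed form $\beta\in\Omega^2_c(X)$ we therefore get, in $H^2(\mathrm{ham}(X))$,
$$[\iota_1\kappa(\beta)]=\Big[\int_X\beta\wedge\sum_{i=0}^n\omega^{n-i}(\omega+\psi)^i\Big]=\binom{n+1}2\Big(\int_X\beta\wedge\omega^{n-1}\Big)[\psi].$$
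This vanishes exactly when $\int_X\beta\wedge\omega^{n-1}=0$, which completes the proof. ∎

## 7. Proof of Theorem D

We use two results of [JV, §5], valid for every connected $X$. The Lie algebra $\widehat{\mathfrak g}$ is perfect. Every continuous real 2-cocycle on $\mathrm{ham}(X)$ has the form $(X_f,X_g)\mapsto\sigma[f\,dg]$ for a linear functional $\sigma$ on $\widehat{\mathfrak g}$.

Define $\Psi(f,g)=[\tilde X_f,\tilde X_g]\in\mathfrak e$, where tildes denote lifts. This is well defined because the kernel is central. It is continuous because the projection is open. By the Jacobi identity, $\ell\circ\Psi$ is a continuous 2-cocycle on $\mathrm{ham}(X)$ for each continuous functional $\ell$ on $\mathfrak e$. So $\ell\Psi(f,g)=\sigma_\ell[f\,dg]$ for some $\sigma_\ell$.

Choose an embedding $(y_1,\dots,y_N):X\to\mathbb R^N$. A left inverse of its differential gives vector fields $v_i$ such that $\beta=\sum_i\beta(v_i)\,dy_i$ for all $\beta\in\Omega^1(X)$. Define a continuous linear map
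$$\Phi:\Omega^1(X)\to\mathfrak e,\qquad\Phi(\beta)=\sum_i\Psi(\beta(v_i),y_i).$$
Then $\ell\Phi(\beta)=\sigma_\ell[\beta]$ for all $\ell$. Continuous functionals separate the points of $\mathfrak e$. Hence $\Phi$ descends to $\widehat{\mathfrak g}$, and $\Phi[f\,dg]=\Psi(f,g)$.

The classes $[f\,dg]$ span $\widehat{\mathfrak g}$, so $\Phi[\alpha]$ is a lift of $X_{\delta\alpha}$ for every $\alpha$. Consequently
$$\Phi[\delta\alpha\,d\delta\beta]=\Psi(\delta\alpha,\delta\beta)=\big[\Phi[\alpha],\Phi[\beta]\big],$$
and $\Phi$ is a homomorphism over $\mathrm{ham}(X)$. Two such homomorphisms differ by a map into the centre, so they agree on commutators. Since $\widehat{\mathfrak g}$ is perfect, they are equal. ∎
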